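# Universality of the Ising torus partition function for finite-range ferromagnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a ferromagnetic Ising model on $\mathbb Z^2$ with an arbitrary square-symmetric interaction of finite range. We show that its critical partition functions on tori converge, along dyadic scales, to those of the $c=1/2$ conformal field theory. Its near-critical limits from the high-temperature side are those of the massive Majorana fermion. No planarity, reflection positivity or small parameter is assumed. The proof uses the double random current on a torus to describe the model on a double cover.

## 1 Introduction

### 1.1 Motivation

Duminil-Copin, Lis and Qian [DLQ1, DLQ2] proved conformal invariance of the critical double random current on the square lattice. Both their crossing estimates and their identification of the limit draw on the exact solvability of the nearest-neighbour Ising model. Currents exist for every ferromagnet, and universality predicts the same conformal limit for every finite-range interaction. One would therefore like currents to identify this limit when no exact solution is available; see [D, Section 8.3].

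Most results on non-planar models concern weak perturbations of the nearest-neighbour model. They cover energy correlations [GGM], the central charge [GM] and, recently, spin correlations and interfaces [O1, O2]. The constant term in the free energy of a torus of fixed shape is part of Open problem 3 in [G]. At arbitrary coupling, Aizenman, Duminil-Copin, Tassion and Warzel [ADTW] proved that critical boundary correlations are asymptotically Pfaffian. Their theorem does not identify a scaling limit.

We identify the limit on tori at arbitrary coupling. The proof has two parts.

- A sum of two currents on a torus describes both two independent Ising models and one Ising model on a double cover. Since avoided crossings are rare, partition functions satisfy an asymptotic product rule under covers.
- This rule is rigid. It expresses all partition functions through one function $G$ on the plane. Thin tori force the Radon transform of $G$ to be $e^{-m|t|}/(2|t|)$, where $m$ may depend on the direction. A second moment then shows that $m$ is constant.

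The use of a second current to repair avoided crossings comes from [ADTW]. Flux parities are treated by switching, as in [DLQ2, Section 2.1]. For graphs embedded in the torus, the product rule is a classical property of Kasteleyn matrices; see [KOS]. The upper bound in (3.1) is a case of Ruozzi's inequality [Ru], and the second moment argument is Helgason's moment condition [H].

### 1.2 Definition of the model

Let $J:\mathbb Z^2\to[0,\infty)$ be finitely supported and invariant under the eight symmetries of the square. Assume that the graph with edges $\{x,y\}$, $J(x-y)>0$, is connected. Write $\beta_c$ for the critical inverse temperature and $p(\beta)$ for the pressure.

For a lattice $\Lambda\subset\mathbb Z^2$ of rank two, let $|\Lambda|$ be its index and $s(\Lambda)$ the length of its shortest nonzero vector. A *character* is a homomorphism $\chi:\Lambda\to\{\pm1\}$. Set
$$Z^\chi(\Lambda):=e^{-p(\beta)|\Lambda|}\sum_\sigma\exp\Big(\beta\sum_{\{x,y\}\bmod\Lambda}J(x-y)\sigma_x\sigma_y\Big),$$
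where $\sigma\in\{\pm1\}^{\mathbb Z^2}$ satisfies $\sigma_{x+v}=\chi(v)\sigma_x$ for all $v\in\Lambda$. We write $Z$ when $\chi$ is the trivial character $\mathbf 1$.

**The free fermion.** For $\mu>0$, define
$$G_\mu(v):=\int_0^\infty e^{-\mu^2t-|v|^2/4t}\frac{dt}{8\pi t^2},\qquad \mathcal F^\mu_\chi(\Lambda):=\exp\Big(-|\Lambda|\sum_{v\in\Lambda\setminus0}\chi(v)G_\mu(v)\Big),$$
and $\mathcal Z_\mu^\chi:=\frac12\sum_\psi\mathcal F_\psi^\mu-\mathcal F^\mu_\chi$.

Let $\Lambda=\langle\lambda,x\rangle$. Let $d$ be the distance from $x$ to $\mathbb R\lambda$, and $d'$ the component of $x$ along $\lambda$. Poisson summation gives
$$2|\Lambda|\sum_{l\in\mathbb Z}\chi(\lambda)^lG_\mu(x+l\lambda)=\sum_{k:\ e^{\mathrm ik|\lambda|}=\chi(\lambda)}e^{-d\sqrt{\mu^2+k^2}+\mathrm ikd'}.\tag{1.1}$$
Hence, with the same range of $k$,
$$\mathcal F^\mu_\chi=\exp\Big(-|\Lambda|\sum_{l\ne0}\chi(\lambda)^lG_\mu(l\lambda)\Big)\prod_k\Big(1-\chi(x)e^{-d\sqrt{\mu^2+k^2}+\mathrm ikd'}\Big).$$
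We define the values at $\mu=0$ and $\mu=\infty$ as limits. As $\mu\to0$, $\mathcal F_{\mathbf 1}^\mu$ is asymptotic to a positive multiple of $\mu$. The other three functions tend to the Jacobi products $|\theta_j(\tau)/\eta(\tau)|$, $j=2,3,4$, where $\tau$ is the modulus of $\Lambda$.

### 1.3 Main results

**Theorem 1.1 (Critical partition functions).** *At $\beta_c$, for every $J$ as above and all $\Lambda$ and $\chi$, $Z^\chi(2^n\Lambda)$ tends to $\mathcal Z_0^\chi(\Lambda)$. In particular,*
$$\lim_{n\to\infty}Z(2^n\Lambda)=\frac{|\theta_2(\tau)|+|\theta_3(\tau)|+|\theta_4(\tau)|}{2|\eta(\tau)|}.$$

The limit is independent of $J$ and depends only on the conformal class of the torus. It is the partition function of the Ising conformal field theory, whose primary fields have dimensions $0$, $1/8$ and $1$.

On the infinite cylinder $\mathbb Z^2/\mathbb Z\lambda$, let $p(\beta)+f(\lambda)$ be the pressure and $\kappa(\lambda)$ the inverse correlation length.

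**Theorem 1.2 (Central charge and spin gap).** *At $\beta_c$, for $\lambda=2^n\lambda_0$ with $\lambda_0\in\mathbb Z^2\setminus0$ fixed,*
$$|\lambda|^2f(\lambda)\to\frac\pi{12},\qquad|\lambda|\kappa(\lambda)\to\frac\pi4 .$$

These are the values $\pi c/6$ and $2\pi\Delta_\sigma$ predicted in [A, BCN, C], with $c=1/2$ and $\Delta_\sigma=1/8$.

**Theorem 1.3 (Near-critical partition functions).** *Let $\beta_n\le\beta_c$ tend to $\beta_c$, and let $N_n\to\infty$ be powers of two. Along a subsequence, there is $\mu\in[0,\infty]$ such that $Z^\chi(N_n\Lambda)\to\mathcal Z^\chi_\mu(\Lambda)$ for all $\Lambda$ and $\chi$. Every $\mu$ occurs for some choice of $\beta_n$.*

For nearest neighbours, these scaling functions go back to Ferdinand and Fisher [FF]. Our proof needs the periods to be divisible by large powers of two, although we do not expect this restriction to be necessary. We make no claim about interfaces or about correlations in the plane.

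**Organization.** Section 2 collects background, and Section 3 develops the estimates on covers. Section 4 identifies the near-critical limit. Section 5 deduces the three theorems.

## 2 Background

Throughout, $\beta\in[\beta_c/2,\beta_c]$ and $s(\Lambda)$ exceeds a large constant. Unless stated otherwise, constants $c,C>0$ depend only on $J$.

### 2.1 Currents and their homology

A cycle of the torus $\mathbb Z^2/\Lambda$ has a displacement in $\Lambda$, and thus a *class* in $\Lambda/2\Lambda$. By additivity, every multigraph with even degrees has a class $[\,\cdot\,]$. For any subgraph, $H(\cdot)$ denotes the group generated by the classes of its cycles.

A sourceless current is a function from edges to $\mathbb N$ with even sum at every vertex. It is sampled with weight $\prod_e(\beta J_e)^{\mathbf n_e}/\mathbf n_e!$ and viewed as a multigraph. Under $\mathbf P$, let $\mathbf n_1,\mathbf n_2$ be independent sourceless currents, $\zeta_1,\zeta_2$ their sets of odd edges, and $\mathbf n=\mathbf n_1+\mathbf n_2$. Let $\phi$ be the random-cluster measure with cluster weight 2 on the torus. We use three standard facts [ADTW, GJ].

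- **Switching.** Given $\mathbf n$, the multigraph $\mathbf n_1$ is a uniform even subgraph of $\mathbf n$. In particular, $[\mathbf n_1]$ is uniform on $H(\mathbf n)$.
- **Sprinkling.** Given the odd edges of a current, the other edges are present independently, each with probability at least $c$.
- **Coupling.** The set $\zeta_1$ is a uniform even subgraph of a sample of $\phi$.

Draw edges as segments, and say that two paths *meet* if their drawings intersect. Two such paths can be joined near the intersection by at most $C$ edges. We call this *gluing*. By sprinkling, it occurs with conditional probability at least $c$. Connected even graphs with distinct nonzero classes always meet.

Set $W_h:=Z\,\mathbf P[[\mathbf n_1]=h]$, so that $Z^\chi=\sum_h\chi(h)W_h$. Define
$$t_\chi:=Z^\chi/Z,\qquad F_\chi:=2W_0-Z^\chi,\qquad q:=1-W_0/Z .$$
Then $Z^\chi=\frac12\sum_\psi F_\psi-F_\chi$, and
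$$t_\chi=\mathbf P[H(\mathbf n)\subset\ker\chi]=\phi[H\subset\ker\chi].$$
So $t_\chi$ decreases and $q$ increases with $\beta$. For distinct nontrivial $\chi,\psi$, the FKG inequality gives
$$t_\chi t_\psi\le\phi[H=0]\le t_{\chi\psi}.\tag{2.1}$$

Given a basis $(\lambda,x)$, let $\varepsilon$ be the character with $\varepsilon(\lambda)=1$ and $\varepsilon(x)=-1$. Put
$$E:=W_0+W_\lambda,\quad A:=W_0-W_\lambda,\quad B:=W_x+W_{x+\lambda},\quad D:=W_x-W_{x+\lambda},$$
and $b:=B/Z$, $\alpha:=2A/Z$. Then $F_{\mathbf 1}=A-B$ and $F_\varepsilon=A+B$. If $\chi(\lambda)=-1$, then $F_\chi=E-\chi(x)D$ and $Z^\chi=A+\chi(x)D$. Since $|D|\le B\le E$, we have $0\le F_\chi\le Z$ for $\chi\ne\mathbf 1$. Moreover,
$$A^2+B^2\le E^2+D^2,\qquad|D|\le\alpha B.\tag{2.2}$$
The first inequality is (2.1). For the second, the coupling and FKG give
$$2|D|/Z\le\phi[H\not\subset\ker\varepsilon,\ \lambda\notin H]\le2b\,\phi[\lambda\notin H]\le2b\alpha .$$

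Finally, for a subgroup $K$ of $\Lambda/2\Lambda$,
$$\mathbf P[\zeta_1\text{ has at least }k\text{ components with class outside }K]\le\phi[H\not\subset K]^k.\tag{2.3}$$
To see this, reveal the components one at a time. The remainder is the odd part of a current on an induced subgraph, whose random-cluster measure is dominated by $\phi$.

### 2.2 The correlation length

Let $\xi$ be the correlation length of the free state along an axis. It is finite for $\beta<\beta_c$, diverges as $\beta\uparrow\beta_c$, and is infinite at $\beta_c$ [ABF, DT]. Reflection symmetry and Griffiths' inequality give $\langle\sigma_0\sigma_x\rangle\le e^{-\|x\|_\infty/\xi}$.

Apply the Simon–Lieb bound
$$\langle\sigma_0\rangle^+_S\le\beta\sum_{u\in S,\,v\notin S}J(u-v)\langle\sigma_0\sigma_u\rangle_S$$
to a box of radius $s(\Lambda)/4$. A union bound yields
$$q(\Lambda)\le C|\Lambda|s(\Lambda)e^{-s(\Lambda)/(C\xi)}.\tag{2.4}$$
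In the other direction, FKG applied to translates of a connection from $0$ to $(2^k,0)$ inside a fixed large box shows that, for dyadic $N\to\infty$,
$$q(N\mathbb Z^2)\ge e^{-N/\xi-o(N)}.\tag{2.5}$$

### 2.3 Circuits in the critical current

We rely on two published results, both valid under our assumptions on $J$.

- [ADTW, Theorem 1.3] At $\beta_c$, the infinite-volume sourceless current almost surely contains infinitely many odd circuits surrounding the origin.
- [Ra, Theorem 1 and Section 2] Every translation-invariant Gibbs state is a mixture of the plus and minus states. The infinite-volume sourceless current has at most one infinite cluster.

**Lemma 2.1.** *For every $\nu>0$ there is $r$ such that the following holds when $\beta$ is close enough to $\beta_c$ and $s(\Lambda)$ is large enough. Given two deterministic paths going from within distance $C$ of a vertex $z$ to distance $r$ from it, $\mathbf n_2$ connects them within distance $2r$ of $z$ with probability at least $1-\nu$.*

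*Proof.* The probability that the current equals $\mathbf k$ on a finite edge set $S$ is the weight of $\mathbf k$ times
$$\Big\langle\sigma_{\partial\mathbf k}\exp\Big(-\beta\sum_{\{x,y\}\in S}J(x-y)\sigma_x\sigma_y\Big)\Big\rangle,$$
where $\partial\mathbf k$ is the set of vertices of odd degree. This observable is even. By [Ra], the torus currents therefore converge locally to the critical infinite-volume current. That current is mixing, because the plus state is. For fixed $r$ there are finitely many pairs of paths, so it suffices to work in infinite volume.

Suppose that all clusters are finite. Then infinitely many distinct clusters contain a circuit surrounding $z$. Each sufficiently distant circuit that lies within distance $r$ meets both paths. For large $r$, we thus find many disjoint opportunities to glue both paths to a circuit, and sprinkling concludes.

Otherwise there is a unique infinite cluster. Choose many well-separated vertices on each path, inside a fixed large ball. By mixing, one vertex of each path belongs to the infinite cluster with high probability. For large $r$, all vertices of the infinite cluster in that ball are connected within distance $r$ of $z$ with high probability. ∎

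## 3 Preliminaries on double covers

### 3.1 The covering lemma

Fix a basis $(\lambda,x)$ of $\Lambda$. Primes refer to $\Lambda'=\ker\varepsilon$ with the basis $(\lambda,2x)$. Let $h=[\mathbf n]$, and consider the events
$$\mathcal T:=\{H(\mathbf n)\subset\ker\varepsilon\}\ \subset\ \mathcal S:=\{\text{every cluster of }\mathbf n\text{ has class in }\ker\varepsilon\}.$$
On $\mathcal T$, each cluster has two disjoint homologous lifts to $\mathbb Z^2/\Lambda'$. Choosing one lift of each cluster defines a class $h'\in\Lambda'/2\Lambda'$. The same definition gives an additive map on the even subgraphs of $\mathbf n$.

**Lemma 3.1.** *If $k\in\Lambda'/2\Lambda'$ has image $\bar k$ in $\Lambda/2\Lambda$, then*
$$W'_k=Z^2\Big(\mathbf P[\mathcal T,\,h'=k]+\tfrac12\mathbf P[\mathcal S\setminus\mathcal T,\,h=\bar k]\Big).$$

*Proof.* A sourceless current on the cover projects to a sourceless current $\mathbf n$. The total weight above $\mathbf n$ is the weight of $\mathbf n$ times the number of sourceless ways to assign one of two lifts to each edge of the multigraph.

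Decompose $\mathbf n$ into closed walks and lift each one continuously. A walk with class outside $\ker\varepsilon$ leaves a source at both lifts of its starting point. Changing the lifts of an edge set changes the sources by the preimage of its boundary. Hence a sourceless assignment exists exactly on $\mathcal S$. The sourceless assignments then form a coset of the space of even subgraphs, so they are as numerous as the splittings $\mathbf n=\mathbf n_1+\mathbf n_2$.

Changing the lifts along a cycle adds the class of its full preimage. This class is $0$ if the cycle has class in $\ker\varepsilon$, and $2x$ otherwise. So the class upstairs is $h'$ on $\mathcal T$, and is uniform among the two classes above $h$ on $\mathcal S\setminus\mathcal T$. ∎

In particular $Z'=Z^2\mathbf P[\mathcal S]$, and
$$t_\varepsilon Z^2\le Z'\le Z^2,\qquad Z^{\psi}(\Lambda')\le t_\varepsilon Z^2\quad\text{if }\psi(2x)=-1.\tag{3.1}$$
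Switching gives $B^2=\frac12Z^2\mathbf P[\mathcal T^c,\varepsilon(h)=1]$ and $E^2=B^2+Z^2\mathbf P[\mathcal T]$. Put $U=\frac12Z^2\mathbf P[\mathcal S^c,\varepsilon(h)=1]$ and $V=Z^2\mathbf P[\mathcal T,h'\notin\{0,\lambda\}]$. Then $B^2-B'=U-V$ and $E^2-E'=U+V$, so
$$|B'-B^2|\le E^2-E'.\tag{3.2}$$

Now let $\pi_1:=\mathbf P[\mathcal S^c,h=\lambda]$ and $\pi_2:=\mathbf P[\mathcal T,h'=2x]$. Since $\mathbf P[\mathcal T,h=0]=\mathbf E[\varepsilon([\mathbf n_1])1_{h=0}]$, the lemma gives
$$W_0'-W'_{2x}=W_0^2+W_\lambda^2-W_x^2-W_{x+\lambda}^2-2\pi_2Z^2,$$
$$W'_\lambda+W'_{\lambda+2x}=2W_0W_\lambda+2W_xW_{x+\lambda}-\pi_1Z^2.$$
Taking the sum and the difference, we obtain
$$E'-D'=E^2-D^2-(\pi_1+2\pi_2)Z^2,\qquad A'-B'=A^2-B^2+(\pi_1-2\pi_2)Z^2.\tag{3.3}$$
Up to the error terms, this is the product rule $F_\chi(\ker\varepsilon)=F_\chi(\Lambda)F_{\chi\varepsilon}(\Lambda)$.

### 3.2 Avoided crossings

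Both error terms vanish for a graph embedded in the torus. In general, we move the offending cycles into $\mathbf n_1$ and let $\mathbf n_2$ connect them.

**Lemma 3.2.** *One always has $\pi_2\le Cb^2$, and hence $W'_{2x}\le CB^2$. If $\beta\to\beta_c$, $s(\Lambda)\to\infty$ and $\phi[H=0]$ stays bounded below, then $\pi_1,\pi_2\to0$.*

*Proof.* Condition on $\mathbf n$ in the event defining $\pi_2$. With probability at least $1/4$, $\zeta_1$ has lifted class $2x$. Decompose it into cycles, whose displacements lie in $\Lambda'$. There are two cases.

First, some displacement may be congruent to $2x$ modulo $2\Lambda'$. It then equals $2w$ with $\varepsilon(w)=-1$. The lift $\wp$ of this cycle to the plane meets $\wp+w$. Indeed, $\wp$ separates the two sides of the narrowest strip parallel to $w$ containing it, and $\wp+w$ touches both boundary lines of that strip.

Otherwise, two displacements are congruent to $\lambda$ and $\lambda+2x$. They are not parallel, so the corresponding lifts $\wp,\wp'$ are such that $\wp$ meets both $\wp'$ and $\wp'+x$.

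In either case, gluing at no more than two places determined by $\zeta_1$ creates a cycle with class outside $\ker\varepsilon$. Sprinkling gives $c\pi_2\le\mathbf P[\mathcal T^c,\varepsilon(h)=1]=2b^2$. Since $\mathbf n_2$ is independent of these places, Lemma 2.1 gives $\pi_2\to0$.

On the event defining $\pi_1$, two clusters have distinct nonzero classes. With conditional probability at least $1/16$, the restrictions of $\mathbf n_1$ to them have those same classes. By bilinearity of the intersection form, $\zeta_1$ then has two components with distinct nonzero classes that are not connected in $\mathbf n$. By (2.3) and Lemma 2.1,
$$\limsup\pi_1\le16\limsup(1-\phi[H=0])^k+16k^2\nu$$
for all $k$ and $\nu$. ∎

**Lemma 3.3.** *If $q(\Lambda)$ is small enough, then $q(2\Lambda)\le Cq(\Lambda)^2$. Moreover, $\log Z(\Lambda)$ and all $\log F_\chi(\Lambda)$ are $O(q(\Lambda))$.*

*Proof.* We have $W'_{2x}\le Cq^2Z^2$ and $W'_\lambda+W'_{\lambda+2x}\le2qZ^2$. Lemma 3.1 for the cover $2\Lambda\subset\Lambda'$ gives
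$$W_{2x}(2\Lambda)\le2W'_0W'_{2x}+2W'_\lambda W'_{\lambda+2x}\le Cq^2Z^4 .$$
Every nonzero class of $2\Lambda$ has this form for a suitable basis. By (3.1), $(1-Cq)Z^4\le Z(2\Lambda)\le Z^4$. This proves the first claim. The second follows by iteration, since $\log Z/|\Lambda|\to0$ as $s(\Lambda)\to\infty$. ∎

Fix a small $\delta_0$ with $C\delta_0\le1/2$, smaller than the value of $q(\mathbb Z^2)$ computed from $\mathcal Z_0$. Call $\Lambda$ **quiet** if $q(\Lambda)\le\delta_0$. For a quiet lattice,
$$q(2^k\Lambda)\le2\delta_0\,2^{-2^k}.\tag{3.4}$$
Let $\xi_*(\beta)$ be the least dyadic $N$ for which $N\mathbb Z^2$ is quiet. By (2.5), $\xi_*\ge\xi\log2$. In particular $\xi_*(\beta_c)=\infty$.

### 3.3 A priori bounds

The next two lemmas take the place of crossing estimates.

**Lemma 3.4.** *Every $\Lambda$ has a nontrivial character $\varepsilon$ with $Z(\ker\varepsilon)\ge cZ(\Lambda)^2$.*

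*Proof.* With probability at least $1/4$ we have $h=0$. Condition on $\zeta_1,\zeta_2$ in this event, and list the components of each that have nonzero class. Let $u$ be the most frequent class, occurring $k$ times, and choose $\varepsilon$ with $\varepsilon(u)=1$.

There are at most $2k$ other listed components, and each meets all those of class $u$. Choose a gluing path for every such pair. An edge lies on boundedly many of these paths. The gluings therefore dominate Bernoulli percolation, with a parameter $c_0>0$, on a complete bipartite graph.

With probability at least $c$, all the other components end up in one cluster. This is clear for bounded $k$, and for large $k$ it fails with probability at most $4k^2(1-c_0^2)^k$. As $h=0$, the event $\mathcal S$ for $\varepsilon$ then occurs. ∎

A lattice is *square* if it is invariant under a quarter turn. The rotation then exchanges two characters, with common ratio $t_1$. It fixes the third nontrivial character, which has ratio $t_3$ and kernel $(1+\mathrm i)\Lambda$.

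**Lemma 3.5.** *Every sufficiently large square lattice satisfies $t_1\ge1/20$ and $Z\le400$.*

*Proof.* Suppose that the first bound fails along a sequence with $s(\Lambda)\to\infty$. By continuity we may take $\beta<\beta_c$. Put $\Lambda_j=(1+\mathrm i)^j\Lambda$. Using (2.4), lower $\beta$ until $\min_{j\ge0}t_1(\Lambda_j)=1/20$, and replace $\Lambda$ by a minimizer. Then $\beta\to\beta_c$, and by (2.1), Lemma 3.2 applies to each $\Lambda_j$.

Choose a basis with $\Lambda'=\Lambda_1$, so that $D=0$ and $A=t_1Z$. Up to errors $o(Z^2)$, relations (3.2) and (3.3) give
$$Z'\ge E'-D'=E^2\ge Z^2/4,\qquad t_3'Z'=A'+D'\le A^2,$$
$$2t_1'Z'=(A'-B')+(E'-D')=(t_1^2+t_3)Z^2 .$$
Thus $(t_1')^2\le t_3'\le4t_1^2+o(1)$. Applying the last relation to $\Lambda_1$ yields
$$t_1(\Lambda_2)\le2\big((t_1')^2+t_3'\big)+o(1)\le16t_1^2+o(1)=\tfrac1{25}+o(1),$$
contrary to minimality.

Finally, (3.1) gives $Z(\Lambda_{j+1})\ge Z(\Lambda_j)^2/400$. Letting $j\to\infty$ proves the second bound. ∎

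Cutting the torus $\langle\lambda,x\rangle$ along $\lambda$ changes partition functions by a factor bounded in terms of $\lambda$ alone. Up to such a factor, $b$ is the probability of a lengthwise random-cluster crossing of the resulting cylinder. Hence, for fixed $\lambda$ and $d\to\infty$,
$$\log Z/|\Lambda|\to f(\lambda),\qquad-\log b/d\to\kappa(\lambda),$$
whatever the component of $x$ along $\lambda$.

**Proposition 3.6.** *One has $0\le f(2\lambda)\le f(\lambda)\le C|\lambda|^{-2}$, and*
$$0\le\log Z-|\Lambda|f(\lambda)\le C\quad\text{if }d\ge|\lambda|/2,\tag{3.5}$$
$$\alpha\le Ce^{-2|\Lambda|(f(\lambda)-f(2\lambda))}\quad\text{if }d\ge|\lambda|.\tag{3.6}$$

*Proof.* By (3.1), $\log Z/|\Lambda|$ decreases under double covers. This gives $0\le f(2\lambda)\le f(\lambda)$ and the lower bound in (3.5). Lemma 3.5 then gives $f(\lambda)\le C|\lambda|^{-2}$.

Iterating Lemma 3.4 produces a descending chain $(\Lambda_k)$ with
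$$\log Z(\Lambda)\le C+|\Lambda|\lim_k\frac{\log Z(\Lambda_k)}{|\Lambda_k|}.$$
If $\bigcap_k\Lambda_k=0$, the limit vanishes. Otherwise the intersection is generated by $2^jv$ with $v$ primitive in $\Lambda$, and the limit is $f(2^jv)\le f(v)$. If $v\ne\pm\lambda$, then $|v|\ge d$ and $|\Lambda|f(v)\le C$. This proves (3.5).

For (3.6), apply $t_\chi\le Z(\ker\chi)/Z^2$ and (3.5) to the two characters with $\chi(\lambda)=-1$. ∎

**Lemma 3.7.** *There is $\delta_1>0$ with the following property. If $b\le\delta_1$ for $\langle\lambda,x\rangle$ and $\alpha\le\delta_1$ for all $\langle\lambda,2^kx\rangle$, $k\ge0$, then $|\log b+\kappa(\lambda)d|\le C$.*

*Proof.* It suffices to prove $cb^2\le b'\le Cb^2$ and iterate. The upper bound follows from $Z'\ge(1-2b)Z^2$ and
$$B'=2W'_{2x}-D'\le CB^2+\alpha'B'.$$

By (2.2), both $W_x$ and $W_{x+\lambda}$ are at least $B/4$. By (2.3), with probability at least $(b/4-8b^3)^2$, we have $[\zeta_1]=x$, $[\zeta_2]=x+\lambda$, and each $\zeta_i$ has exactly one component with class outside $\ker\varepsilon$. If these two components have different classes, they meet. If not, some component has class $\lambda$ and meets both. At most two gluings therefore produce $\mathcal S\setminus\mathcal T$, and Lemma 3.1 gives $B'\ge cB^2$. ∎

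## 4 Identification of the near-critical limit

This section proves the following statement.

**Proposition 4.1.** *Let $\beta_n<\beta_c$ tend to $\beta_c$. Along a subsequence, there is $m\in[c,C]$ such that, for all $k\in\mathbb Z$, $\Lambda$ and $\chi$,*
$$F_\chi(2^k\xi_*\Lambda)\to\mathcal F_\chi^{2^km}(\Lambda).$$

### 4.1 The limiting product rule

Call $\Lambda$ *balanced* if $|\Lambda|\le4s(\Lambda)^2$. Let $\ell_j$ be the largest value of $s(\Lambda)$ among balanced lattices $\Lambda\subset2^j\mathbb Z^2$ that are not quiet. It is nonincreasing in $j$. For $2^j\le\sqrt\xi$, the lower bound on $\xi_*$ and (2.4) give
$$c\xi\le\ell_j\le C\xi\log\xi .$$
Let $I=\lfloor\sqrt{\log\xi}\rfloor$. By pigeonholing, there is $j$ with $2^{j+2I}\le\sqrt\xi$ and $\ell_{j+2I}\ge\ell_j/2$. Set $L_n=\ell_j$ and $\mathbb L_n=2^{j+I}\mathbb Z^2$.

All limits in $n$ are now taken along a fixed nonprincipal ultrafilter. A *vector* is a sequence $v=(v_n)$ with $|v_n|=O(L_n)$ and $v_n\in2^{-k}\mathbb L_n$ for some fixed $k$. We write $v\in\mathbb L$ if $k=0$. The *position* of $v$ is $\bar v=\lim v_n/L_n$. A *lattice* is spanned by two vectors with independent positions.

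We measure lengths in units of $L_n$, so $f$ and $\kappa$ are multiplied by $L_n^2$ and $L_n$. We keep the same letters for the limits. An estimate valid for every vector in a bounded region holds uniformly in the discrete, up to $o(1)$, because one may choose the worst $v_n$. We do not yet know that $f(v)$ depends only on $\bar v$.

The choice of scale has two consequences. First, some lattice contained in $2\mathbb L$ has $q\ge\delta_0$. Second, every balanced lattice with $s>1$ is quiet. Since lattices can be halved, (3.4) and Lemma 3.3 give
$$|\log F_\chi(\Lambda)|+|\log Z(\Lambda)|\le Ce^{-cs(\Lambda)}\quad\text{for balanced }\Lambda\text{ with }s(\Lambda)>1.\tag{4.1}$$

**Lemma 4.2.** *For every lattice, $0<F_\chi<\infty$, and*
$$F_\chi(\ker\varepsilon)=F_\chi(\Lambda)F_{\chi\varepsilon}(\Lambda)\quad\text{for all }\chi\text{ and all }\varepsilon\ne\mathbf 1.\tag{4.2}$$

*Proof.* Proposition 3.6 gives $1\le Z<\infty$. Call $\Lambda$ tight if all $t_\chi$ are positive. By (3.1), $t_\varepsilon(\Lambda)>0$ whenever $\ker\varepsilon$ is tight. By (2.1), $\Lambda$ is therefore tight as soon as two of its sublattices of index two are.

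Choose the two sublattices that omit a given shortest vector. This operation halves $|\Lambda|/s^2$ if it is at least $2$, and otherwise leaves it at most $4$. After finitely many repetitions, all the lattices obtained are balanced and quiet. So every lattice is tight, and Lemma 3.2 gives (4.2).

Descending to a quiet sublattice in (4.2) shows that $F_{\mathbf 1}>0$. Finally, $F_\varepsilon\ge F_{\mathbf 1}$. ∎

### 4.2 Expansion over periods

We now solve (4.2) in terms of the cylinder pressures. With $\mathrm{Mob}$ the Möbius function, set
$$\gamma(v):=\tfrac12f(v)+\sum_{j\ge1}2^{j-2}f(2^jv),\qquad G(v):=\sum_{j\ge1\text{ odd}}\mathrm{Mob}(j)\gamma(jv).$$
By Proposition 3.6, these series converge uniformly already in the discrete. Inverting them gives
$$\gamma(v)=\sum_{j\ge1\text{ odd}}G(jv)\ge0,\qquad f(v)=-\sum_{j\ne0}(-1)^jG(jv).$$
Proposition 3.6 and (4.1), applied to square lattices, give
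$$\gamma(v)+|G(v)|\le C|v|^{-2}e^{-c|v|}.\tag{4.3}$$

**Lemma 4.3.** *For every lattice and every character,*
$$\log F_\chi(\Lambda)=-|\Lambda|\sum_{v\in\Lambda\setminus0}\chi(v)G(v).$$

*Proof.* Let $\Delta(\Lambda,\chi)=|\Lambda|^{-1}\log F_\chi+\sum_{v\ne0}\chi(v)G(v)$. By (4.2),
$$\Delta(\ker\varepsilon,\chi)=\tfrac12\big(\Delta(\Lambda,\chi)+\Delta(\Lambda,\chi\varepsilon)\big).\tag{4.4}$$
Work among the sublattices of a fixed lattice, on which constants may now depend. For balanced sublattices, $|\Delta|\le Ce^{-cs}$. We first extend this decay to the others.

Take a basis with $d\ge|\lambda|/2$. Write $\Delta_{\sigma\sigma'}(\lambda,x)$ for the value at the character with $\chi(\lambda)=\sigma$ and $\chi(x)=\sigma'$. Put $S(\lambda,x)=\sum_{\sigma,\sigma'}\sigma'\Delta_{\sigma\sigma'}$. Relation (4.4) gives
$$S(\lambda,x)=S(2\lambda,x)+S(2\lambda,x+2\lambda).$$
Iterate until the first basis vector has length comparable to $d$. This produces $O(d/|\lambda|)$ balanced lattices, so $|S(\lambda,x)|\le Ce^{-cd}$. The same bound holds for $S(\lambda,x+\lambda)=\sum\sigma\sigma'\Delta_{\sigma\sigma'}$. Consequently $|\Delta_{\sigma+}-\Delta_{\sigma-}|\le Ce^{-cd}$.

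By (4.4), $\Delta_{\sigma\pm}(\lambda,2^kx)$ then has a limit $\Delta_\sigma(\lambda)$ as $k\to\infty$, and
$$|\Delta_{\sigma\pm}(\lambda,x)-\Delta_\sigma(\lambda)|\le Ce^{-cd}.$$
Now $E\le Z\le2E$, and $E$ is the mean of the two $F_\chi$ with $\chi(\lambda)=-1$. So (3.5) gives $\Delta_-(\lambda)=f(\lambda)-f(\lambda)=0$.

With $x$ fixed, (4.4) next gives $\Delta_+(\lambda)=2^j\Delta_+(2^j\lambda)$. Comparison with a balanced lattice $\langle2^j\lambda,2^kx\rangle$ bounds the right side by $C2^je^{-c2^j}$. Hence $\Delta_+(\lambda)=0$. Using a reduced basis, we conclude that $|\Delta|\le Ce^{-c\sqrt{|\Lambda|}}$ for every sublattice.

For the three nontrivial characters, (4.4) gives
$$\Delta(\Lambda,\chi_1)=\Delta(\ker\chi_2,\chi_1)+\Delta(\ker\chi_3,\chi_1)-\Delta(\ker\chi_1,\chi_2).$$
After $k$ iterations we have $3^k$ terms, each of size at most $Ce^{-c2^{k/2}}$. So $\Delta$ vanishes at nontrivial characters. Then $\Delta(\Lambda,\mathbf 1)=2\Delta(\ker\varepsilon,\mathbf 1)$, and iteration shows that this vanishes too. ∎

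### 4.3 Thin tori

For $\Lambda=\langle\lambda,x\rangle$, define
$$R_\lambda(x):=2|\Lambda|\sum_{l\in\mathbb Z}G(x+l\lambda),\qquad\Gamma(\lambda):=4|\lambda|\gamma(\lambda).$$
We have $\Gamma(\lambda)\le C/|\lambda|$ and
$$\Gamma(\lambda)-\Gamma(2\lambda)=2|\lambda|\big(f(\lambda)-f(2\lambda)\big)\ge0.\tag{4.5}$$
Lemma 4.3 gives
$$M_\lambda(x):=\log\frac{A+B}{A-B}=2\sum_{j\ge1\text{ odd}}\frac{R_\lambda(jx)}j\ \ge\ 4|\Lambda|\sum_l\gamma(x+l\lambda).\tag{4.6}$$
The inequality is obtained by grouping the odd multiples of each primitive vector. For $|\lambda|\le1$ and $d\ge d_0>0$, Lemma 4.3 and (4.3) also give, with constants depending on $d_0$,
$$M_\lambda(x)\le Ce^{-cd},\qquad\log(A/E)=-\Gamma(\lambda)d+O(1).\tag{4.7}$$

The next lemma says that a single exponential survives when $\Gamma$ is large.

**Lemma 4.4.** *For every $d_0>0$ there are $K,C$ with the following property. If $\Gamma(\lambda)\ge K$, there is $m(\lambda)\in[0,\infty]$ such that*
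$$|R_\lambda(x)-e^{-m(\lambda)d}|\le Ce^{-\Gamma(\lambda)d}\quad\text{for all }x\text{ with }d\ge d_0 .$$

*Proof.* Note that $R_\lambda(x)=\frac12(R_{2\lambda}(x)+R_{2\lambda}(x+\lambda))$. By (4.5), we may double $\lambda$ finitely many times, without changing $\Gamma$, and assume that $f(\lambda)>f(2\lambda)$.

By (3.2), (4.2) and (2.2),
$$|B'-B^2|\le D^2-D'\le\alpha^2B^2+\alpha'B'.$$
Also $A'-A^2=B'-B^2$ and $B\le A$. So $\rho=B/A$ satisfies $\rho(2x)=\rho(x)^2(1+O(e^{-\Gamma d}))$. Iteration gives
$$\rho(x)=e^{-md}\big(1+O(e^{-\Gamma d})\big),\qquad m=-\lim_k\frac{\log\rho(2^kx)}{2^kd}.$$

We must check that $m$ does not depend on $x$. By (3.6) and the limiting inequality $b\le\alpha/2$, Lemma 3.7 applies to the discrete lattices $\langle\lambda_n,2^kx_n\rangle$ when $k$ is large. Together with (4.7), it shows that $m=\kappa(\lambda)-\Gamma(\lambda)$.

Finally, invert (4.6):
$$R_\lambda(x)=\sum_{j\ge1\text{ odd}}\frac{\mathrm{Mob}(j)}j\operatorname{artanh}\rho(jx).$$
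By (4.7), $\rho$ is bounded away from $1$. Replacing $\rho(jx)$ by $e^{-mjd}$ therefore costs $O(e^{-\Gamma d})$ in total, and turns the sum into $e^{-md}$. ∎

To find vectors with large $\Gamma$, we average over the second period. For a function $g$ such as $\gamma$ or $G$, let $\bar g$ be the density on $\mathbb R^2\setminus0$ of the vague limit of
$$\frac{|\mathbb L_n|}{L_n^2}\sum_{v\in\mathbb L_n\setminus0}g_n(v)\,\delta_{v/L_n}.$$

**Lemma 4.5.** *The function $\bar\gamma$ is not zero.*

*Proof.* Some lattice in $2\mathbb L$ has $q>0$. By Lemma 4.3, there is thus $x\in\mathbb L$ with $\gamma(2x)>0$.

Suppose that $\bar\gamma=0$. Pick $\lambda\in\mathbb L$ uniformly in the ball of radius $\delta/2$ about $\delta\bar x^\perp/|x|$. For each $j$ and each $l\ne0$, the point $jx+l\lambda$ ranges over a set of positive density, so $\gamma(jx+l\lambda)$ has mean zero. A diagonal choice gives $\lambda$ such that $\gamma$, and hence $G$, vanishes on $\Lambda\setminus\mathbb Zx$, where $\Lambda=\langle\lambda,x\rangle$.

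Lemma 4.3 now gives $q(\Lambda)=O(\delta)$, whereas (4.6) gives $q(2\Lambda)\ge c(x)\delta$. For small $\delta$, this contradicts Lemma 3.3. ∎

**Lemma 4.6.** *Fix a unit vector $u$ and $K>0$. For all large $i$, every $\lambda\in\mathbb L$ with $\bar\lambda=2^{-i}u$ satisfies $\Gamma(\lambda)\ge K$.*

The idea is that $D$ is negligible at most scales. Then $A/E$ and $B/E$ are squared when $x$ is doubled. If neither were small, halving $x$ would bring both close to $1$, which (2.2) forbids.

*Proof.* Choose a strip $\Sigma$ parallel to $u$, at positive distance from $0$, with $\int_\Sigma\bar\gamma>0$. In the discrete, take it parallel to $\lambda_n$. Let $v=2^a\lambda$ with $0\le a\le i$. Let $y$ be uniform in $\mathbb L\cap\Sigma$ modulo $2^{i+k}\lambda$, where $k$ is chosen below.

By (4.6), the mean of $M_v(y)$ is bounded below, and by (4.7), $M_v(y)$ is bounded above. So $B/A\ge c_1$ for $\langle v,y\rangle$ with probability at least $c_1$, where $c_1$ depends only on $\Sigma$.

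Suppose that $\Gamma(\lambda)<K$. By (4.5) and (4.7), $A/E\ge c_2(K,\Sigma)$ for $\langle v,y\rangle$. Fix $k$ with $(c_1c_2)^{2^{-k}}\ge0.9$.

The product rule gives
$$M_v(x)=\tfrac12\big(M_{2v}(x)+M_{2v}(x+v)\big),\qquad M_{2v}(x)-M_v(x)=\log\frac{E+D}{E-D},$$
where $E,D$ refer to $\langle v,x\rangle$. For $x=2^{-j}y$ with $0\le j\le k$, the law of $x$ is invariant under translation by $v$. Thus the $M_{2^a\lambda}(x)$, $0\le a\le i$, form a martingale, bounded independently of $i$.

Its increments are orthogonal. Hence, for some $a<i$, their mean squares sum over $j$ to $O(1/i)$. For that $a$, we can choose $y$ with $B/A\ge c_1$ for $\langle v,y\rangle$, and with $|D|/E=O(i^{-1/2})$ for all $\langle v,2^{-j}y\rangle$, $0\le j\le k$.

By (3.2) and (4.2), each doubling along this chain squares $A/E$ and $B/E$ up to $O(i^{-1/2})$. Both ratios are therefore at least $0.9-o(1)$ for $\langle v,2^{-k}y\rangle$. For large $i$, this contradicts $A^2+B^2\le E^2+D^2$. ∎

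### 4.4 Proof of Proposition 4.1

We identify $G$ first on average and then pointwise. The following observation is used twice. If a function $g$ on $\mathbb R^2$ satisfies (4.3) and its integrals over almost all lines in each direction vanish, then $g=0$ almost everywhere. Indeed, $\int(e^{\mathrm iw\cdot v}-1)g(v)\,dv=0$ for all $w$ by Fubini, and differentiation shows that $vg(v)$ has zero Fourier transform.

**Claim 1.** *There is $m\in(0,\infty)$ with $\bar G=G_m$.*

Fix a direction $u$. Apply Lemma 4.4 to the vectors of Lemma 4.6, average over $x$, and let $i\to\infty$. We obtain $m(u)\in[0,\infty]$ such that
$$\int_{\mathbb R}\bar G(tu^\perp+ru)\,dr=\frac{e^{-m(u)|t|}}{2|t|}\quad\text{for almost every }t .$$
The value $m(u)=\infty$ is excluded by (4.6) and Lemma 4.5. Multiplying by $t^2$ and integrating gives
$$\frac1{m(u)^2}=\int_{\mathbb R^2}(v\cdot u^\perp)^2\,\bar G(v)\,dv<\infty .$$
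The right side is a quadratic form in $u$, invariant under a quarter turn. It is therefore constant on the unit circle. So $\bar G$ has the same line integrals as $G_m$, and the claim follows.

Put $g(v)=G(v)-G_m(\bar v)$. Average Lemma 4.4 once more, now for a fixed $\lambda\in\mathbb L$. By Claim 1, we may replace $m(\lambda)$ by $m$ within the same error. With (1.1) and $\Gamma(\lambda)\le C/|\lambda|$, we get
$$|\lambda|\,\Big|\sum_lg(x+l\lambda)\Big|\le Ce^{-c\Gamma(\lambda)}\quad\text{if }d\ge d_0\text{ and }\Gamma(\lambda)\ge K,\tag{4.8}$$
with constants depending on $d_0$.

**Claim 2.** *For every sequence $k_n\in\mathbb R^2$, the function $v\mapsto e^{\mathrm ik_n\cdot v}g_n(v)$ has zero average.*

The pairs $(\bar v,\lim e^{\mathrm ik_n\cdot v_n})$, $v\in\mathbb L$, form a subgroup of $\mathbb R^2\times U(1)$ that projects onto $\mathbb R^2$. It is closed, by a diagonal argument. Its identity component therefore contains the graph of a continuous character of $\mathbb R^2$.

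Subtracting $w/L_n$ from $k_n$ only multiplies the average by $e^{-\mathrm iw\cdot v}$, so we may assume that this character is trivial. For all $u$ and $i$, there is then $\lambda\in\mathbb L$ with $\bar\lambda=2^{-i}u$ and $e^{\mathrm ik_n\cdot\lambda_n}\to1$. Multiply the sum in (4.8) by $e^{\mathrm ik_n\cdot x_n}$, average over $x$, and use Lemma 4.6. All line integrals of the average vanish, which proves the claim.

**Claim 3.** *$g(x)=0$ for every $x\in\mathbb L$ with $\bar x\ne0$.*

By Claim 2, $g$ has zero average on each sublattice $j\mathbb L$. Hence $\bar\gamma(v)=\sum_{j\text{ odd}}G_m(jv)\ge c|v|^{-2}$ for small $v$.

Fix $x_0\ne0$, let $X$ be the ball of radius $|x_0|/2$ about $x_0$, and let $u\perp x_0$ be a unit vector. By the last bound and (4.3), a positive proportion of the $\lambda\in\mathbb L$ within distance $\delta/10$ of $\delta u$ satisfy $\Gamma(\lambda)\ge c/\delta$. Call this set $\mathcal A$, and let $T_lg(x)$ be the mean of $g(x+l\lambda)$ over $\lambda\in\mathcal A$.

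Given $\nu>0$, choose $\delta$ small and then $l_0$ large. By (4.8) and (4.3),
$$|g(x)|\le\nu+\sum_{0<|l|\le l_0}|T_lg(x)|\quad\text{whenever }\bar x\in X.\tag{4.9}$$

Let $P_n=L_n^2/|\mathbb L_n|$. Multiply $g_n$ by a smooth cutoff, compactly supported away from $0$ and equal to $1$ at the points involved. By Claim 2, its discrete Fourier transform is $o(P_n)$, uniformly in the frequency. Since $|\mathcal A|\ge c(\delta)P_n$, Parseval's identity gives
$$\sum_{x/L_n\in X}|T_lg_n(x)|^2\le\frac{o(P_n^2)}{|\mathcal A|}=o(P_n).$$
As $\nu$ and $x_0$ are arbitrary, (4.9) shows that $|g|$ has zero average. For any fixed $x$, the points $x+l\lambda$, $\lambda\in\mathcal A$, have positive density, so $T_lg(x)=0$. A second use of (4.9) proves the claim.

By Lemma 4.3, $F_\chi(\Lambda)=\mathcal F_\chi^m(\bar\Lambda)$ for every lattice $\Lambda\subset\mathbb L$. This covers all dilations of a fixed integer lattice by powers of two comparable to $L_n$.

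By the choice of $\delta_0$, dyadic squares whose side is a small multiple of $L_n$ are not quiet, while those of side larger than $L_n$ are. So $\xi_*/L_n$ has a positive finite limit. In units of $\xi_*$, the mass lies in $[c,C]$, because
$$q(\xi_*\mathbb Z^2)\le\delta_0<q(\tfrac12\xi_*\mathbb Z^2).$$
Only countably many limits appear in the proposition, so they are attained along a subsequence. ∎

## 5 Proofs of the main theorems

### 5.1 Proofs of Theorems 1.1 and 1.3

Pass to a subsequence along which $N_n/\xi_*(\beta_n)$ converges in $[0,\infty]$. If the limit is positive and finite, Proposition 4.1 applies. If it is infinite, Proposition 4.1 with large $k$, followed by Lemma 3.3, gives $\mu=\infty$.

It remains to show that $\mu=0$ when $N_n/\xi_*\to0$. This case includes $\beta_n=\beta_c$, and thus Theorem 1.1. Let $t^0_\chi=\mathcal Z_0^\chi/\mathcal Z_0$. These ratios are positive, by Jacobi's identity $\theta_3^4=\theta_2^4+\theta_4^4$.

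**Upper bound on the ratios.** For a dyadic $K$, lower $\beta_n$ until $q(KN_n\mathbb Z^2)=\delta_0$. By Lemma 3.3, we then have $\xi_*=KN_n$. Proposition 4.1 and monotonicity in $\beta$ give, as $K\to\infty$,
$$\limsup t_\chi(N_n\Lambda)\le t_\chi^0(\Lambda)\quad\text{for all }\Lambda,\chi.\tag{5.1}$$

**Lower bound on the ratios.** Put
$$\omega:=F_{\mathbf 1}/Z=\tfrac12\Big(\sum_{\chi\ne\mathbf 1}t_\chi-1\Big).$$
This quantity vanishes for $t^0$. By (5.1), it suffices to show that $\liminf\omega(N_n\Lambda)\ge0$.

Suppose not, and fix a small $\delta>0$. Lowering $\beta_n$ slightly, we may assume that $\beta_n<\beta_c$ and $\omega(N_n\Lambda)\le-\delta$. By (2.4), there is a largest dyadic $N_n'\ge N_n$ with $\omega(N'_n\Lambda)\le-\delta$. Choose $\beta_n'\le\beta_n$ at which $\omega(N_n'\Lambda)=-\delta$.

Then $\beta'_n\to\beta_c$. Also $N_n'/\xi_*(\beta_n')\to0$, since $\omega$ has a positive limit in the cases already treated. So (5.1) holds for $(\beta_n',N_n')$.

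In the limit along this sequence, $t_\chi(\Lambda)=t^0_\chi(\Lambda)+O(\delta)$. For small $\delta$, Lemma 3.2 applies, and (3.1) and (3.3) give $\omega(\Lambda')=O(\delta)$. By (5.1), the ratios of $\Lambda'$ are also within $O(\delta)$ of $t^0$. For $\chi(\lambda)=-1$, the product rule reads
$$\frac{Z'}{Z^2}=\frac{(F_\chi/Z)(F_{\chi\varepsilon}/Z)}{F'_\chi/Z'},\qquad\frac{\omega(\Lambda')}{\omega(\Lambda)}=\frac{F_\varepsilon}Z\cdot\frac{Z^2}{Z'}.\tag{5.2}$$
Repeat this for $2\Lambda\subset\Lambda'$. The free fermion satisfies the same identities, and $\mathcal F^\mu_{\mathbf 1}(2\Lambda)/\mathcal F^\mu_{\mathbf 1}(\Lambda)\to2$ as $\mu\to0$. Hence
$$\omega(2\Lambda)/\omega(\Lambda)=2+O(\delta).$$
Thus $\omega(2N_n'\Lambda)<-\delta$ at $\beta_n'$, and by monotonicity also at $\beta_n$. This contradicts the choice of $N_n'$. Therefore $t_\chi\to t^0_\chi$ for all lattices.

**Normalization.** By the first identity in (5.2), for each $j$,
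$$\frac{Z(2^jN_n\Lambda)^4}{Z(2^{j+1}N_n\Lambda)}\to\mathcal Z_0(\Lambda)^3 .$$
Proposition 3.6 bounds $\log Z(2^kN_n\Lambda)$ uniformly in $k$ and $n$, so
$$\log Z(N_n\Lambda)=\sum_{j<k}4^{-j-1}\log\frac{Z(2^jN_n\Lambda)^4}{Z(2^{j+1}N_n\Lambda)}+O(4^{-k}).$$
Letting $n$ and then $k$ tend to infinity gives $Z(N_n\Lambda)\to\mathcal Z_0(\Lambda)$.

Finally, $\mathcal F^\mu_{\mathbf 1}/\mathcal F^\mu_\varepsilon$ increases strictly from $0$ to $1$ with $\mu$. The discrete ratio on $N_n\mathbb Z^2$ is continuous in $\beta$. It tends to $0$ at $\beta_c$ and to $1$ at each fixed $\beta<\beta_c$. So every $\mu$ occurs. ∎

### 5.2 Proof of Theorem 1.2

Take $x=K\lambda^\perp$ with $K$ a large integer. The product formula gives $\log\mathcal Z_0=\pi K/12+O(1)$. By Theorem 1.1 and (3.5), every limit point of $|\lambda|^2f(\lambda)$ is within $C/K$ of $\pi/12$. This proves the first limit.

It follows that $|\lambda|^2(f(\lambda)-f(2\lambda))\to\pi/16$. By (3.6), $\alpha\le\delta_1$ for all $\langle\lambda,2^kx\rangle$ once $K$ and $n$ are large. Theorem 1.1 also gives
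$$b\to\frac{|\theta_2|}{|\theta_2|+|\theta_3|+|\theta_4|}(\mathrm iK)=e^{-\pi K/4+O(1)}.$$
By Lemma 3.7, every limit point of $|\lambda|\kappa(\lambda)$ is within $C/K$ of $\pi/4$. ∎

## References

[A] I. Affleck, *Universal term in the free energy at a critical point and the conformal anomaly*, Phys. Rev. Lett. 56 (1986).

[ABF] M. Aizenman, D. Barsky, R. Fernández, *The phase transition in a general class of Ising-type models is sharp*, J. Stat. Phys. 47 (1987).

[ADTW] M. Aizenman, H. Duminil-Copin, V. Tassion, S. Warzel, *Emergent planarity in two-dimensional Ising models with finite-range interactions*, Invent. Math. 216 (2019).

[BCN] H. Blöte, J. Cardy, M. Nightingale, *Conformal invariance, the central charge, and universal finite-size amplitudes at criticality*, Phys. Rev. Lett. 56 (1986).

[C] J. Cardy, *Conformal invariance and universality in finite-size scaling*, J. Phys. A 17 (1984).

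[D] H. Duminil-Copin, *100 years of the (critical) Ising model on the hypercubic lattice*, arXiv:2208.00864.

[DLQ1] H. Duminil-Copin, M. Lis, W. Qian, *Conformal invariance of double random currents I: identification of the limit*, arXiv:2107.12985.

[DLQ2] H. Duminil-Copin, M. Lis, W. Qian, *Conformal invariance of double random currents II: tightness and properties in the discrete*, arXiv:2107.12880.

[DT] H. Duminil-Copin, V. Tassion, *A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model*, Comm. Math. Phys. 343 (2016).

[FF] A. Ferdinand, M. Fisher, *Bounded and inhomogeneous Ising models I*, Phys. Rev. 185 (1969).

[G] A. Giuliani, *Scaling limits and universality of Ising and dimer models*, arXiv:2110.09372.

[GGM] A. Giuliani, R. Greenblatt, V. Mastropietro, *The scaling limit of the energy correlations in non integrable Ising models*, arXiv:1204.4040.

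[GJ] G. Grimmett, S. Janson, *Random even graphs*, Electron. J. Combin. 16 (2009).

[GM] A. Giuliani, V. Mastropietro, *Universal finite size corrections and the central charge in non solvable Ising models*, arXiv:1211.3030.

[H] S. Helgason, *The Radon Transform*, Birkhäuser, 1980.

[KOS] R. Kenyon, A. Okounkov, S. Sheffield, *Dimers and amoebae*, Ann. of Math. 163 (2006).

[O1] OpenAI, *Conformal universality of bulk Ising correlations under weak interactions*, preprint, 2026.

[O2] OpenAI, *SLE3 universality for weak finite-range Ising interactions*, preprint, 2026.

[Ra] A. Raoufi, *Translation-invariant Gibbs states of the Ising model: general setting*, Ann. Probab. 48 (2020).

[Ru] N. Ruozzi, *The Bethe partition function of log-supermodular graphical models*, NIPS, 2012.
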